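\documentclass[11pt]{article}

\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{algorithm}
\usepackage[noend]{algpseudocode}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{observation}[theorem]{Observation}

\newcommand{\eps}{\varepsilon}
\newcommand{\E}{\mathbb{E}}
\newcommand{\tO}{\widetilde{O}}
\newcommand{\tTheta}{\widetilde{\Theta}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\rank}{\operatorname{rank}}
\newcommand{\poly}{\operatorname{poly}}
\newcommand{\polylog}{\operatorname{polylog}}
\newcommand{\Query}{\mathsf{Query}}
\newcommand{\Residual}{\mathsf{Residual}}
\algrenewcommand\textproc{\textsf}

\title{Local Computation of Maximal Independent Set\\ and Maximal Matching:\\
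A Near-Quadratic Lower Bound in the Degree\\ and Tight Bounds for Adjacency Matrices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study local computation algorithms (LCAs) for Maximal Independent Set
(MIS) and Maximal Matching. Ghaffari (FOCS 2022) solved both problems with
$\poly(\Delta)\log n$ probes on graphs of maximum degree $\Delta$, and asked
whether the dependence on $\Delta$ can be made linear or quadratic.
First, we show that it cannot be made linear: both problems require
$\Omega(\Delta^2/\log^3\Delta)$ probes, already for $n=\Delta^4$.

Second, we determine the probe complexity of both problems on general graphs
in the adjacency matrix model. It is $\tTheta(n^{4/3})$ for MIS and
$\tTheta(n^{3/2})$ for Maximal Matching. Our algorithms start from the
idea behind the MIS size estimator of Mahabadi and Tarnawski (2026): solving
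a random prefix of a graph leaves a sparse residual graph. They
pre-solve such a prefix, and our hard instances can be viewed as such prefixes.
\end{abstract}

\section{Introduction}
\label{sec:intro}

A \emph{local computation algorithm} (LCA)~\cite{RTVX11,ARVX12} gives access
to a solution that is too large to write down. It receives a query about one
piece of the solution, makes a few probes to the input, and answers.
Different queries share a random seed and nothing else. We say that an LCA
solves a problem \emph{with $q$ probes} if, for every $n$-vertex input graph,
with probability at least $1-1/n$ over the seed, every query is answered
within $q$ probes and the answers together form a valid solution. In the
\emph{adjacency list model}, a probe returns the degree or the $i$-th
neighbor of a vertex. In the \emph{adjacency matrix model}, it tells whether
two vertices are adjacent. Any vertex may be probed at any time, and probes
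are the only resource we count. The notation $\tO$ and $\tTheta$ hides
$\polylog n$ factors.

\paragraph{Maximal Independent Set and Maximal Matching.}
An independent set or a matching is \emph{maximal} if it is not properly
contained in another one. An LCA for Maximal Independent Set (MIS) is asked
whether a given vertex is in the set. An LCA for Maximal Matching is asked
whether a given edge is in the matching. MIS has been a benchmark for LCAs
since the model was introduced, partly because matching, vertex cover and
coloring problems reduce to it.

\paragraph{Local MIS.}
On graphs of maximum degree $\Delta$, the first LCAs for MIS used a number of
probes at least exponential in $\Delta$~\cite{RTVX11,ARVX12}. After several
improvements~\cite{LRY17,Gha16,GU19}, Ghaffari~\cite{Gha22} reached
$\poly(\Delta)\log n$. His exponent is large, and he asked ``whether one can
achieve a better---e.g., linear or quadratic---dependency on $\Delta$.''

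There were reasons to hope for a linear bound. The recursive oracle for the
random-greedy MIS~\cite{NO08} makes $O(\Delta)$ calls in expectation from a
random vertex~\cite{YYI09}. Moreover, Kapralov, Mitrovi\'c, Norouzi-Fard and
Tardos~\cite{KMNT20} gave an LCA with $O(\Delta\log n)$ probes for a matching
that is within a constant factor of maximum.

Apart from the linear bound of Parnas and Ron~\cite{PR07}, the lower bounds
in $\Delta$ that we know of either restrict the algorithm or concern a harder
problem. The random-greedy oracle can make nearly $\Delta^2$ calls from a
worst-case edge~\cite{KMNT20}. Non-adaptive LCAs need
$\Delta^{\Omega(\log\Delta/\log\log\Delta)}$ probes~\cite{ABGS25}. A
$(1-\eps)$-approximate maximum matching needs $\Delta^{\Omega(1/\eps)}$
probes~\cite{BRR23}, which is tight for bipartite graphs~\cite{CR26}. None of
these excludes an LCA for MIS with $\Delta\polylog n$ probes.

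\paragraph{First contribution.}
We show that no such LCA exists, and that no exponent below $2$ is possible.

\begin{theorem}[bounded degree]\label{thm:degree}
For all sufficiently large $\Delta$ and all $n\ge\Delta^4$, every LCA for MIS
or for Maximal Matching on $n$-vertex graphs of maximum degree at most
$\Delta$ needs
\[
  \Omega\big(\Delta^2/\log^3\Delta\big)
\]
probes. This holds even if both list probes and matrix probes are available.
For MIS it holds even if one probe returns an entire adjacency list.
\end{theorem}

Taking $n=\Delta^4$ rules out $\Delta^{2-\eps}\polylog n$ probes for every
fixed $\eps>0$. In view of~\cite{KMNT20}, a maximal matching is therefore
polynomially harder to compute locally than a constant-factor approximate
one. Theorem~\ref{thm:degree} settles the linear case of Ghaffari's question.
It does not decide whether a quadratic bound can be attained.

\paragraph{Graphs of unbounded degree.}
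For large $\Delta$, a $\poly(\Delta)$ bound exceeds the size of the input,
and one wants a bound in terms of $n$. In the adjacency matrix model,
Mahabadi, Roghani, Tarnawski and Vakilian~\cite{MRTV26} estimated the
\emph{size} of an MIS with $\tO(n^{3/2})$ probes. Mahabadi and
Tarnawski~\cite{MT26}, and independently Kiss and
Kooroshnezhad~\cite{KK26}, improved this to $\tO(n^{4/3})$. They run greedy
on a random prefix of the vertices, and then run the recursive oracle on the
residual graph without ever constructing that graph. Size estimation needs
the oracle to be fast only at a random vertex, whereas an LCA must be fast at
every vertex.

\paragraph{Second contribution.}
We show that the prefix approach is fast at every vertex, and that no LCA of
any kind does substantially better.

\begin{theorem}[adjacency matrix]\label{thm:matrix}
On $n$-vertex graphs in the adjacency matrix model:
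\begin{enumerate}
\item[(i)] MIS has an LCA with $O(n^{4/3}\log^5 n)$ probes, and every LCA for
it needs $\Omega(n^{4/3}/\log^3 n)$ probes;
\item[(ii)] Maximal Matching has an LCA with $O(n^{3/2}\log^4 n)$ probes, and
every LCA for it needs $\Omega(n^{3/2}/\log^3 n)$ probes.
\end{enumerate}
\end{theorem}

\paragraph{Related work and borrowed ideas.}
The MIS algorithm in Theorem~\ref{thm:matrix} is the membership oracle
of~\cite{MT26} with memoization, except that it inspects the prefix solution
in greedy order, as in~\cite{KK26}. What we add is its worst-case analysis.
The sparsifying effect of a random prefix is older; see,
e.g.,~\cite{BFS12}. Our Lemma~\ref{lem:sparse} needs it for an arbitrary
maximal solution, and is proved by the union bound from the filtering
technique of Lattanzi, Moseley, Suri and Vassilvitskii~\cite{LMSV11}.
Treating acceptance probabilities as polynomials is classical~\cite{NS94},
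and the difficulty of approximating $|y|$ by polynomials underlies lower
bounds in statistics~\cite{LNS99,CL11}. Dalirrooyfard, Makarychev, Mitrovi\'c
and Ramachandran~\cite{DMMR26} proved that on trees the recursive oracle makes
$\poly(\Delta)$ calls in expectation from any vertex. Our
Proposition~\ref{prop:lifetime} also concerns a fixed start vertex, but bounds
a different quantity by a different method.

\section{Technical Overview}
\label{sec:overview}

\subsection{A random prefix as a hard instance}

Consider the rook graph of a rectangular board, in which two cells are
adjacent if they share a row or a column. Each of its maximal independent
sets has size exactly $\min\{\#\text{rows},\#\text{columns}\}$. Now keep only
a random prefix of the cells, about $D$ per row. This graph has degree
$O(D)$. By sparsification, any MIS of the prefix leaves only a small part of
the full board undominated. Its size is therefore still
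$\min\{\#\text{rows},\#\text{columns}\}$, up to a relative error of
$O(\log D/D)$. In~\cite{MT26}, sparsification says that little work remains
after the prefix. Here it says that whoever solves the prefix has done
nearly all the work.

We make the number of rows depend on hidden bits, each of which decides
whether two rows are merged. If the bits are independent with mean
$\frac12+t$, the normalized size of every MIS is close to
$\frac32+\min\{t,0\}$. This function has a corner at $t=0$.

An LCA that reads at most $Q$ bits per query cannot produce such a corner.
Its expected output size is a polynomial in $t$, and on an interval of length
about $1/\sqrt Q$ this polynomial is very close to one of degree $O(\log D)$.
By a theorem of Bernstein it must then miss the corner by about $1/\sqrt Q$,
up to logarithmic factors. Hence $Q$ is at least about $D^2$.

With adjacency lists, a probe reads $O(1)$ bits, which gives
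Theorem~\ref{thm:degree}. With an adjacency matrix, most probes read no bit at
all, which gives the lower bounds in Theorem~\ref{thm:matrix}.

\subsection{The prefix oracle at a worst-case vertex}

Give the vertices exponential ranks, and let $\tau(u)$ be the time at which
greedy removes $u$. Pre-solving the vertices of rank below $r$ costs about
$(nr)^2$ probes. A later call at a surviving vertex $u$ scans about
$n\tau(u)$ positions. It must also recognize the neighbors that the prefix
discarded. The relative-degree bound of~\cite{MT26} controls this cost on
average. We use a variant that holds separately for each survivor: if it has
many discarded neighbors, then most of them were discarded early and are
cheap to recognize.

It remains to show that $\sum_u\tau(u)=\tO(1/r)$, where $u$ ranges over the
survivors visited from a fixed root. We do so by comparing the residual
graphs at two times $s\le r$. If the visited set has many neighbors that are
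alive between $s$ and $r$, then its own survival was unlikely. A likelihood
ratio makes this precise although the set is chosen adaptively. Averaging
over $s$ gives a differential inequality for a potential in which a vertex
discarded at time $\tau<r$ keeps weight $(\tau/r)^{3/2}$. The total cost comes
out as $\tO(n^2r^2+n/r)$, and we take $r=n^{-1/3}$.

\section{Lower Bounds via a Random Prefix}
\label{sec:lower}

Here we prove Theorem~\ref{thm:degree} and the lower bounds in
Theorem~\ref{thm:matrix}. We may assume that an LCA with $q$ probes answers
``no'' whenever it would exceed $q$ probes.

\subsection{The approximation-theory black box}

\begin{theorem}[Bernstein~\cite{Ber14}]\label{thm:bernstein}
There is a constant $c>0$ such that every real polynomial $P$ of degree at
most $d$, where $d\ge1$, satisfies
$\max_{y\in[-1,1]}\big|P(y)-|y|\big|\ge c/d$.
\end{theorem}

\subsection{The instance}

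Let $D$ be a sufficiently large even integer and let $K\in\{D^2,D^3\}$. Put
\[
  M=DK,\qquad \sigma=\lceil 30K\ln D/D\rceil .
\]
The board has $2K$ \emph{half-rows} $(j,h)\in[K]\times\{0,1\}$ and $3K/2$
\emph{columns}. A \emph{placement} assigns to each of $M$ \emph{items} $u$ a
half-row $(j(u),h(u))$ and a column $c(u)$. We choose all these values
independently and uniformly. The \emph{block} $(j,c)$ consists of the two
cells in column $c$ and half-rows $(j,0),(j,1)$.

A string $x\in\{0,1\}^K$ groups the half-rows into \emph{rows}. If $x_j=1$,
then $(j,0)$ and $(j,1)$ are separate rows. If $x_j=0$, they form one row,
named $(j,0)$. There are $K+|x|$ rows, where $|x|=\sum_jx_j$. We define two
graphs.
\begin{itemize}
\item The vertices of $G_x$ are the items. Two items are adjacent if they
share a row or a column.
\item The bipartite graph $B_x$ has $[K]\times\{0,1\}$ on one side and the
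columns on the other. Each item gives an edge between its row and its column,
and parallel edges are identified. If $x_j=0$, then $(j,1)$ is isolated.
\end{itemize}
We add isolated vertices to reach $n$ vertices, and do not count them as
part of any solution. Adjacency lists are sorted by vertex name, with
$[K]\times\{0,1\}$ ordered lexicographically. Let
\[
  \mu(x)=\min\{K+|x|,\ 3K/2\}.
\]

\begin{lemma}[sparsification]\label{lem:sparse}
With probability at least $1-D^{-2}$, the placement has the following
property. For every $x$, every MIS of $G_x$ and every maximal matching of
$B_x$ has size between $\mu(x)-\sigma$ and $\mu(x)$.
\end{lemma}
\begin{proof}
Fix $\sigma$ half-rows and $\sigma$ columns. An item lands in their
intersection with probability $\sigma^2/(3K^2)$. The intersection is thus
empty with probability at most $\exp(-D\sigma^2/(3K))\le D^{-10\sigma}$. There
are at most $(2K)^{2\sigma}\le D^{8\sigma}$ choices, so with probability at
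least $1-D^{-2}$ every such intersection contains an item.

A solution of size $k$ uses exactly $k$ rows and $k$ columns, so
$k\le\mu(x)$. If $k\le\mu(x)-\sigma$, then at least $\sigma$ rows and $\sigma$
columns are unused. The unused rows contain at least $\sigma$ half-rows, so
some item lies in an unused row and an unused column. It can be added to the
solution, which is therefore not maximal.
\end{proof}

\subsection{Shallow decision trees cannot follow a corner}

A \emph{tracker of depth $Q$} is a random tuple $(T_1,\dots,T_M)$ of decision
trees on $\{0,1\}^K$, each of depth at most $Q$ and with outputs in $\{0,1\}$,
such that
\[
  \Big|\E\sum_{u=1}^M T_u(x)-\mu(x)\Big|\le2\sigma
  \qquad\text{for every }x\in\{0,1\}^K .
\]

\begin{proposition}[depth of a tracker]\label{prop:tracker}
Every tracker has depth $\Omega(D^2/\log^3D)$.
\end{proposition}
\begin{proof}
Increasing $Q$ if necessary, assume $Q\ge\ln D$. Assume also that no tree
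reads a bit twice. For $t\in[-\frac12,\frac12]$, let $x$ have independent bits
of mean $\frac12+t$, and put
\[
  g(t)=\frac1K\,\E\sum_u T_u(x),
\]
where the expectation is over $x$ and the tracker.

\textbf{The function $g$ has a corner.}
We have $\E\big||x|-(\frac12+t)K\big|\le\sqrt K/2$, and $\mu(x)$ is a
$1$-Lipschitz function of $|x|$. Therefore
\begin{equation}\label{eq:corner}
  \big|g(t)-\tfrac32-\min\{t,0\}\big|
  \le\frac{2\sigma}K+\frac1{2\sqrt K}=O\Big(\frac{\log D}D\Big).
\end{equation}

\textbf{The function $g$ is smooth.}
A leaf reached by reading $a$ ones and $b$ zeros has probability
$(\frac12+t)^a(\frac12-t)^b$. So $g$ is a real polynomial, and we may evaluate
it at complex $t$. Put $\beta=|\frac12+t|+|\frac12-t|\ge1$. By induction on the
depth, the sum of $|\frac12+t|^a|\frac12-t|^b$ over the leaves of one tree is
at most $\beta^Q$. The parallelogram law gives
\[
  \beta^2\le2\big(|\tfrac12+t|^2+|\tfrac12-t|^2\big)=1+4|t|^2 .
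\]
Since there are $M=DK$ trees, $|g(t)|\le D\,e^{2Q|t|^2}$ for all
$t\in\mathbb C$.

Let $\rho=\sqrt{\ln D/Q}\le1$. On the circle $|t|=\rho$ we have $|g|\le D^3$.
By Cauchy's estimate, the coefficient of $t^i$ in $g$ is at most
$D^3\rho^{-i}$ in absolute value. Let $g_d$ consist of the terms of $g$ of
degree at most $d=\lceil4\log_2D\rceil$. Then
\begin{equation}\label{eq:taylor}
  |g(t)-g_d(t)|\le D^32^{-d}\le1/D\qquad\text{for }|t|\le\rho/2 .
\end{equation}

\textbf{Comparing the two.}
Substitute $t=\rho y/2$ and use $\min\{t,0\}=(t-|t|)/2$. By \eqref{eq:corner}
and \eqref{eq:taylor}, the polynomial
$P(y)=y-\frac4\rho\big(g_d(\rho y/2)-\frac32\big)$ is within
$O(\log D/(\rho D))$ of $|y|$ on $[-1,1]$. Its degree is at most $d$, so
Theorem~\ref{thm:bernstein} gives $\rho=O(\log^2D/D)$. Hence
$Q=\ln D/\rho^2=\Omega(D^2/\log^3D)$.
\end{proof}

\subsection{From an LCA to a tracker}
\label{sec:reduction}

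Fix an LCA with $q$ probes on $n\ge D^2$ vertices. Once the placement and the
seed are fixed, its execution depends only on $x$. For each item $u$ we
obtain a decision tree $T_u$, which reads bits of $x$ when it needs them to
answer a probe.

For MIS, $T_u$ runs the LCA on $G_x$ with query $u$. For Maximal Matching,
$T_u$ first reads $x_{j(u)}$. This determines the edge given by $u$, and also
whether an item of smaller index gives the same edge. If one does, $T_u$
outputs $0$. Otherwise it runs the LCA on $B_x$ with that edge as the query.

Whenever the LCA succeeds, $\sum_uT_u(x)$ is the size of its solution.

\begin{lemma}[truncation]\label{lem:truncate}
Let the placement be either random, or fixed and with the property in
Lemma~\ref{lem:sparse}. Suppose that for every $x$, every seed and every $u$,
the tree $T_u$ reads more than $Q$ bits of $x$ with probability at most
$D^{-2}$ over the placement. Then $Q=\Omega(D^2/\log^3D)$.
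\end{lemma}
\begin{proof}
Cut each tree at depth $Q$, with output $0$ at the new leaves. For each $x$,
this changes $\E\sum_uT_u(x)$ by at most $M/D^2$. Before the cut, the sum is
within $\sigma$ of $\mu(x)$ unless the placement or the LCA fails, which has
probability at most $2/D^2$. It is always within $M$ of $\mu(x)$. The total
error is at most $\sigma+3M/D^2\le2\sigma$. So the cut trees form a tracker,
and Proposition~\ref{prop:tracker} applies.
\end{proof}

\subsection{Bounded degree}

\begin{proof}[Proof of Theorem~\ref{thm:degree}]
Let $D$ be the largest even integer with $4D\le\Delta$, and let $K=D^3$. Before
padding, both graphs have at most $D^4\le n$ vertices. We fix a placement with
the property in Lemma~\ref{lem:sparse} such that, in addition,
\begin{enumerate}
\item[(a)] each index $j$ and each column receives at most $2D$ items, and
\item[(b)] each column has at most three \emph{crowded} blocks, meaning blocks
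with two or more items.
\end{enumerate}
Such a placement exists. By the Chernoff bound, (a) fails with probability
$O(D^3e^{-D/3})$. A given column has four crowded blocks with probability at
most $\big(KM^2(3K^2/2)^{-2}\big)^4\le D^{-4}$, so (b) fails with probability
$O(1/D)$. By (a), all graphs $G_x$ and $B_x$ have maximum degree at most
$4D\le\Delta$.

In $G_x$, the single bit $x_{j(u)}$ determines the whole adjacency list of an
item $u$. So every probe reads at most one bit.

In $B_x$, the bit $x_j$ determines the list of $(j,h)$, and hence also every
matrix probe involving $(j,h)$. In the list of a column, a block with one item
contributes exactly one entry. The bits of the crowded blocks therefore
determine the length of the list and the block behind each entry. One more bit
identifies a requested entry. So every probe reads at most four bits.

In both cases Lemma~\ref{lem:truncate} applies with $Q=4q+1$.
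\end{proof}

\subsection{Adjacency matrices}

We use a standard form of the Chernoff bound. Suppose that each of at most $q$
trials succeeds with probability at most $p$ given the past. Then the number
of successes exceeds $6qp+2\log_2D$ with probability at most $D^{-2}$.

\begin{proof}[Proof of the lower bound in Theorem~\ref{thm:matrix}(i)]
Let $D$ be the largest even integer with $D^3\le n$, let $K=D^2$, and let the
placement be random. Call a probe $(w,w')$ of two distinct items a \emph{hit}
if $j(w)=j(w')$. The tree reads $x_{j(w)}$ on a hit and reads nothing
otherwise.

Fix $x$, the seed, the query, and all values $h(\cdot)$ and $c(\cdot)$. As the
LCA runs, we record whether each probe is a hit. We also \emph{expose} an item
$w$, by recording $j(w)$, once it has taken part in a hit or in $K/2$ probes.
The record determines the answers to all probes so far. Every bit read is
$x_{j(w)}$ for some exposed item $w$.

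Let $w$ be unexposed, and condition on the record and on $j(w')$ for all
$w'\ne w$. The only constraint on $j(w)$ is that it differs from the values of
the fewer than $K/2$ items with which $w$ has been probed. So it is uniform on
a set of at least $K/2$ values. Hence a probe that involves an unexposed item
is a hit with probability at most $2/K$, given the record.

Each such hit exposes at most two items, and at most $4q/K$ items take part in
$K/2$ probes. So Lemma~\ref{lem:truncate} applies with $Q=O(q/K+\log D)$. It
gives $q=\Omega(KD^2/\log^3D)=\Omega(n^{4/3}/\log^3n)$.
\end{proof}

\begin{proof}[Proof of the lower bound in Theorem~\ref{thm:matrix}(ii)]
Let $D$ be the largest even integer with $4D^2\le n$, let $K=D^2$, and let the
placement be random. We may assume $q+1\le K^2/2$. A probe of $(j,h)$ against a
column $c$ reads $x_j$ if the block $(j,c)$ is nonempty. No other probe needs a
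bit.

Fix $x$, the seed and the item $u$. Reveal the contents of the block of $u$,
and then of each block when it is first probed. This determines the answers to
the probes. The unrevealed items stay independent and uniform over the
unrevealed blocks, of which there are at least $K^2$. So each newly probed
block is nonempty with probability at most $M/K^2=1/D$.
Lemma~\ref{lem:truncate} applies with $Q=O(q/D+\log D)$, and gives
$q=\Omega(D^3/\log^3D)=\Omega(n^{3/2}/\log^3n)$.
\end{proof}

\section{Near-Optimal Algorithms for Adjacency Matrices}
\label{sec:upper}

We now prove the upper bounds in Theorem~\ref{thm:matrix}. Let $G=(V,E)$ be a
graph. We write $N(u)$ and $N[u]$ for open and closed neighborhoods, and
$N[Y]=\bigcup_{u\in Y}N[u]$.

\subsection{The algorithm}

The seed gives each vertex an independent exponential rank of mean $1$. Let
$I$ be the greedy MIS in order of increasing rank.
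Algorithm~\ref{alg:member} decides whether $v\in I$. It computes the part $S$
of $I$ with rank below $r$, and runs the recursive oracle
of~\cite{NO08,YYI09} on $G-N[S]$. The rest of $I$ is the greedy MIS of that
graph, so the answer is always correct. Only the number of probes is random.

\begin{algorithm}[ht]
\caption{The LCA for MIS, with $r=n^{-1/3}$.}
\label{alg:member}
\begin{algorithmic}[1]
\Procedure{Member}{$v$}
  \State probe all pairs of vertices of rank below $r$, and let $S$ be their greedy MIS
  \If{$\rank(v)<r$} \Return whether $v\in S$ \EndIf
  \If{\textbf{not} $\Residual(v)$} \Return \textbf{false} \EndIf
  \State \Return $\Query(v)$
\EndProcedure
\Procedure{Residual}{$y$}
  \For{$z\in S$ in order of increasing rank}
    \If{$(y,z)\in E$} \Return \textbf{false} \EndIf
  \EndFor
  \State \Return \textbf{true}
\EndProcedure
\Procedure{Query}{$u$} \Comment{memoized within one call of \textsf{Member}}
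  \For{$y\in V$ with $r\le\rank(y)<\rank(u)$, in order of increasing rank}
    \If{$(u,y)\in E$}
      \If{$\Residual(y)$}
        \If{$\Query(y)$} \Return \textbf{false} \EndIf
      \EndIf
    \EndIf
  \EndFor
  \State \Return \textbf{true}
\EndProcedure
\end{algorithmic}
\end{algorithm}

\subsection{Residual graphs and transcripts}

Fix a root $v$. Until Section~\ref{sec:count}, the graph and the time $r>0$ are
arbitrary.

A \emph{configuration} is a locally finite set $\omega\subseteq
V\times(0,\infty)$ of \emph{points} with distinct times. Scan the points by
time, and \emph{select} $(w,t)$ if no point of $N[w]\times(0,t)$ was selected.
The \emph{removal time} $\tau(u)$ is the time of the first selected point on
$N[u]$, or $\infty$ if there is none. Every point $(w,t)\in\omega$ has
$\tau(w)\le t$. The \emph{residual set} at time $r$ is
$R_r=\{u:\tau(u)\ge r\}$. It depends only on the points before time $r$.

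The \emph{visited set} $X$ is the smallest set that contains $v$ and obeys the
rule
\begin{equation}\label{eq:rule}
  u\in X,\quad w\in N[u],\quad (w,t)\in\omega,\quad t\le\tau(u)
  \qquad\Longrightarrow\qquad w\in X .
\end{equation}
Each application of the rule has $\tau(w)\le\tau(u)$. With
$\max\varnothing=0$, put
\[
  \ell(w)=\max\{\tau(u):u\in X\cap N[w]\},\qquad
  \cA=\{(w,t):0<t\le\ell(w)\}.
\]
Thus $\ell(w)\le\tau(v)$ for all $w$. The \emph{transcript} of $\omega$ is
$\omega\cap\cA$. When needed, a subscript names the configuration.

From now on, $\omega$ is a Poisson process of rate $1$ on each vertex, and
$\cF_r$ is the $\sigma$-field of its points before time $r$. We take $\rank(u)$
to be the time of the first point on $u$. Only first points can be selected,
so the selected points are those of $I$. The call $\Query(u)$ scans only ranks
up to $\tau(u)$. Hence $\Query$ is called only on vertices of $X\cap R_r$.

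\begin{observation}[prefix decomposition]\label{obs:prefix}
Suppose that $v\in R_r$, and let $\omega_r=\omega\cap(R_r\times[r,\infty))$.
Then $X_{\omega_r}=X\cap R_r$. Moreover, $\ell_{\omega_r}(w)=\ell(w)$ if
$\ell(w)\ge r$, and $\ell_{\omega_r}(w)=0$ otherwise.
\end{observation}
\begin{proof}
From time $r$ on, $\omega$ and $\omega_r$ have the same selected points, so
their removal times agree on $R_r$. All points on $R_r$ have time at least $r$.
Removal times do not increase along \eqref{eq:rule}, so a vertex of
$X\cap R_r$ is reached from $v$ through $R_r$ only. Both claims follow.
\end{proof}

\begin{lemma}[a transcript is a certificate]\label{lem:cert}
If two configurations $\xi$ and $\xi'$ agree on $\cA_\xi$, then
$X_{\xi'}=X_\xi$ and $\ell_{\xi'}=\ell_\xi$.
\end{lemma}
\begin{proof}
We show by induction on $t$ that a point $(w,t)\in\xi\cap\cA_\xi$ is selected
in both configurations or in neither. We have $w\in X_\xi$, so
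$N[w]\times(0,\tau_\xi(w)]\subseteq\cA_\xi$. If the point is selected in $\xi$,
then $\tau_\xi(w)=t$, and by induction nothing blocks it in $\xi'$. Otherwise
it is blocked by the selected point at time $\tau_\xi(w)<t$, which by induction
is also selected in $\xi'$.

It follows that the removal times agree on $X_\xi$. Rule \eqref{eq:rule} then
generates the same set in both configurations.
\end{proof}

Call a finite configuration $\zeta\subseteq V\times[r,\infty)$ \emph{closed} if
$\zeta\subseteq\cA_\zeta$ and $\tau_\zeta(v)<\infty$. In that case $X_\zeta$
consists of $v$ and the vertices that carry a point of $\zeta$. Let $d\zeta$ be
the measure on finite configurations that, on $j$-point sets, is $1/j!$ times
the $j$-fold product of Lebesgue measure on $V\times[r,\infty)$.

\begin{lemma}[law of a transcript]\label{lem:density}
Let $v\in U\subseteq V$, and let $\xi$ be a Poisson process of rate $\theta>0$
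on $U\times[r,\infty)$. Its transcript is almost surely closed. On closed
configurations it has density
\[
  \one[X_\zeta\subseteq U]\;\theta^{|\zeta|}
  \exp\Big(-\theta\sum_{w\in U}(\ell_\zeta(w)-r)_+\Big)
\]
with respect to $d\zeta$.
\end{lemma}
\begin{proof}
Almost surely $\tau_\xi(v)<\infty$. By Lemma~\ref{lem:cert}, applied in both
directions, a finite set $\zeta\subseteq\xi$ is the transcript if and only if
it is closed and $\xi\setminus\zeta$ has no point in $\cA_\zeta$. The
multivariate Mecke formula~\cite[Theorem~4.4]{LP17} states that for measurable
$F\ge0$,
\[
  \E\sum_{\text{finite }\zeta\subseteq\xi}F(\zeta,\xi\setminus\zeta)
  =\int_{\zeta\subseteq U\times[r,\infty)}\theta^{|\zeta|}\,
   \E F(\zeta,\xi)\,d\zeta .
\]
The exponential in the statement is the probability that $\xi$ has no point in
$\cA_\zeta$, so the claim follows.
\end{proof}

\subsection{Comparing two prefixes}

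The next lemma is the form of sparsification that we need. Like the
relative-degree bound of~\cite{MT26}, it also accounts for vertices that did
not survive. For $Y\subseteq V$ and $0\le s\le r$, put
\[
  H_Y(s,r)=\sum_{w\in N[Y]}\big(\min\{\tau(w),r\}-s\big)_+ .
\]

\begin{lemma}[price of survival]\label{lem:survive}
For every fixed set $Y$,
$\ \E\big[\one[Y\subseteq R_r]\,e^{H_Y(s,r)}\mid\cF_s\big]=\one[Y\subseteq R_s]$.
\end{lemma}
\begin{proof}
Assume $Y\subseteq R_s$, since otherwise both sides vanish. Delete the points
in $N[Y]\times[s,\infty)$ and condition on all other points. Let $\kappa(w)$ be
the removal times after the deletion, so that $\kappa=\infty$ on $Y$. Let
\[
  W=\{(w,t):w\in N[Y],\ s\le t<\min\{\kappa(w),r\}\},
\]
and restore the deleted points in order of time.

Suppose that none of them lies in $W$. Then each one before time $r$ is
blocked, and nothing changes before time $r$. So $Y\subseteq R_r$, and
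$H_Y(s,r)$ equals the measure $|W|$. If instead some restored point lies in
$W$, then the earliest such point is selected, and it removes a vertex of $Y$
before time $r$. The first case has probability $e^{-|W|}$, which proves the
identity.
\end{proof}

We now apply this to the visited set. For $0<s\le r$ and $\theta>0$, define
\begin{align*}
  a(s,r)&=\sum_{w\in R_s}(\ell(w)-r)_+,\qquad a(r)=a(r,r),\\
  m(r)&=\big|\{(w,t)\in\omega\cap\cA:w\in R_r\}\big|,\\
  L(s,r,\theta)&=H_{X\cap R_r}(s,r)+a(r)-\theta\,a(s,r)+m(r)\ln\theta .
\end{align*}
Note that $N[X\cap R_r]=\{w:\ell(w)\ge r\}$ and $|X\cap R_r|\le1+m(r)$.

\begin{lemma}[two-prefix bound]\label{lem:two}
$\E\,e^{L(s,r,\theta)}\le2$.
\end{lemma}
\begin{proof}
If $v\notin R_r$, then $\ell<r$ everywhere and $L=0$. This case contributes at
most $1$.

Now condition on $\cF_r$ and suppose that $v\in R_r$. Then $\omega_r$ is a
Poisson process of rate $1$ on $R_r\times[r,\infty)$. Let $\zeta$ be its
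transcript. By Observation~\ref{obs:prefix} and Lemma~\ref{lem:cert},
\[
  X\cap R_r=X_\zeta,\qquad m(r)=|\zeta|,\qquad
  (\ell(w)-r)_+=(\ell_\zeta(w)-r)_+ .
\]
By Lemma~\ref{lem:density}, the density of $\zeta$ cancels the factor
$e^{a(r)}$ in $e^L$. Therefore
\[
  \E\big[\one[v\in R_r]\,e^L\mid\cF_r\big]
  =\int_{\text{closed}}\one[X_\zeta\subseteq R_r]\,e^{H_{X_\zeta}(s,r)}\;
   \theta^{|\zeta|}\exp\Big(-\theta\sum_{w\in R_s}(\ell_\zeta(w)-r)_+\Big)d\zeta .
\]
Take the conditional expectation given $\cF_s$ inside the integral. There
$X_\zeta$ is a fixed set and the last two factors are $\cF_s$-measurable. So
Lemma~\ref{lem:survive} replaces the first two factors by
$\one[X_\zeta\subseteq R_s]$. If $v\notin R_s$, the resulting integrand is
zero. Otherwise it is the density in Lemma~\ref{lem:density} for $U=R_s$ and
rate $\theta$, and it integrates to $1$.
\end{proof}

\subsection{The total lifetime of the visited vertices}

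\begin{proposition}[total lifetime]\label{prop:lifetime}
Let $n\ge3$ and $r\in[1/n,1]$. For every finite graph and every root $v$, with
probability at least $1-11n^{-10}$,
\[
  \sum_{u\in X\cap R_r}\tau(u)=O\Big(\frac{\log^4n}{r}\Big).
\]
\end{proposition}
\begin{proof}
For $\rho>0$, put $c_w=\min\{\tau(w)/\rho,1\}$ and
\[
  \bar L(\rho)=\int_0^1L(z^2\rho,\rho,z^2)\,dz,\qquad
  \Phi(\rho)=\rho^2\sum_wc_w^{3/2}\,(\ell(w)-\rho)_+ .
\]
Since $c_w=1$ on $R_\rho$, we have $\rho^2a(\rho)\le\Phi(\rho)$.

\textbf{An identity for $\Phi$.}
For $c\in[0,1]$,
\[
  \int_0^1(c-z^2)_+\,dz=\tfrac23c^{3/2},\qquad
  \int_0^1z^2\,\one[z^2\le c]\,dz=\tfrac13c^{3/2},\qquad
  \int_0^1\ln z^2\,dz=-2 .
\]
These give
\[
  \bar L(\rho)=\Gamma(\rho)+a(\rho)-2m(\rho),\qquad\text{where}\quad
  \Gamma(\rho)=\sum_{w:\,\ell(w)\ge\rho}c_w^{3/2}\big(\rho-\ell(w)/3\big).
\]
The function $\Phi$ is continuous and piecewise smooth. Consider the term of a
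vertex $w$ with $\ell=\ell(w)>\rho$, and write $\tau=\tau(w)$.
\begin{itemize}
\item If $\rho>\tau$, the term is $\tau^{3/2}\rho^{1/2}(\ell-\rho)$. Its
derivative is $-\frac32\rho\,c_w^{3/2}(\rho-\ell/3)$.
\item If $\rho<\tau$, the term is $\rho^2(\ell-\rho)$. Its derivative is
$-\frac32\rho\,[(\rho-\ell/3)-(\ell-\rho)]$.
\end{itemize}
Summing over $w$, for all but finitely many $\rho$ we get
\begin{equation}\label{eq:identity}
  -\Phi'(\rho)=\tfrac32\rho\,\big[\Gamma(\rho)-a(\rho)\big]
  =\tfrac32\rho\,\big[\bar L(\rho)+2(m(\rho)-a(\rho))\big].
\end{equation}

\textbf{Bounding the right-hand side.}
Let $\eps=1/\ln n$ and $T=10\ln n$, and put
$\Lambda(\rho)=\max\{0,\bar L(\rho),L(\rho,\rho,e^\eps)\}$. We have
$L(\rho,\rho,e^\eps)=\eps m(\rho)-(e^\eps-1)a(\rho)$ and
$e^\eps-1\le\eps+\eps^2$. Hence
\begin{equation}\label{eq:points}
  m(\rho)\le(1+\eps)\,a(\rho)+\Lambda(\rho)/\eps .
\end{equation}
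Lemma~\ref{lem:two} and Jensen's inequality give $\E e^{\bar L(\rho)}\le2$, and
so $\E e^{\Lambda(\rho)}\le5$. Applying Jensen's inequality again,
$\E\exp(\frac1T\int_0^T\Lambda)\le5$. Also $\tau(v)\le\rank(v)$. By Markov's
inequality, with probability at least $1-11n^{-10}$,
\[
  \tau(v)\le T,\qquad \Lambda(r)\le T,\qquad
  \int_0^T\Lambda(\rho)\,d\rho\le T^2 .
\]
Assume that these hold. In particular, $\Phi(T)=0$.

\textbf{Integrating.}
By \eqref{eq:identity} and \eqref{eq:points}, for $\rho\le T$,
\[
  -\Phi'(\rho)\le\frac{5T}{\eps}\Lambda(\rho)+\frac{3\eps}{\rho}\Phi(\rho),
  \qquad\text{that is,}\qquad
  -\big(\rho^{3\eps}\Phi(\rho)\big)'\le\frac{5T}\eps\rho^{3\eps}\Lambda(\rho).
\]
So $\Phi(\rho)\le(Tn)^{3\eps}\cdot5T^3/\eps=O(\log^4n)$ on $[1/n,T]$. On that
interval, \eqref{eq:points} now gives
\[
  |X\cap R_\rho|\le1+O(\log^4n)/\rho^2+\Lambda(\rho)/\eps .
\]
All vertices of $X$ are removed by time $T$, so
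\[
  \sum_{u\in X\cap R_r}\tau(u)
  =r\,|X\cap R_r|+\int_r^T|X\cap R_\rho|\,d\rho
  =O\Big(\frac{\log^4n}r\Big). \qedhere
\]
\end{proof}

\subsection{Counting the probes}
\label{sec:count}

We return to Algorithm~\ref{alg:member}, with $|V|=n$ and $r=n^{-1/3}$. By
Chernoff bounds at the times $2^i/n$, with probability $1-O(n^{-9})$,
\begin{equation}\label{eq:ranks}
  |\{y:\rank(y)\le t\}|=O(nt+\log n)\qquad\text{for all }t\ge0 .
\end{equation}

\begin{lemma}[cost of one call]\label{lem:call}
With probability $1-O(n^{-9})$, the following holds for every $u\in R_r$. The
call $\Query(u)$ makes $O(n\,\tau(u)\log n)$ probes, including its $\Residual$
tests and excluding its recursive calls.
\end{lemma}
\begin{proof}
By \eqref{eq:ranks} and $\tau(u)\ge r$, the call scans $O(n\tau(u))$ vertices.
It runs $\Residual$ only on the set
$C_u=\{y\in N(u):r\le\rank(y)\le\tau(u)\}$. The test at $y$ looks only at
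ranks up to $\lambda_y=\min\{\tau(y),r\}$, so it costs $O(n\lambda_y+\log n)$.
It therefore suffices to show that $\sum_{y\in C_u}\lambda_y=O(\tau(u)\log n)$.

Apply Lemma~\ref{lem:survive} with $Y=\{u\}$ and $s=0$. By Markov's inequality
and a union bound, with probability at least $1-n^{-9}$, every $u\in R_r$ has
\begin{equation}\label{eq:relative}
  \sum_{y\in N(u)}\lambda_y\le10\ln n .
\end{equation}
Condition on $I$ and on the ranks of its vertices. This fixes all removal
times, and we assume that they satisfy \eqref{eq:relative}. The only constraint
on the other ranks is that $\rank(y)>\tau(y)$ for each $y\notin I$. So these
ranks are independent, and each $\rank(y)-\tau(y)$ is exponential with mean
$1$.

Each $y\in N(u)\setminus I$ thus lies in $C_u$ independently, with probability
at most $\tau(u)$. At most one vertex of $I$ lies in $C_u$. By
\eqref{eq:relative}, the sum $\sum_{y\in C_u}\lambda_y$ has conditional mean
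$O(\tau(u)\log n)$. Its terms are independent and at most $r\le\tau(u)$. A
Chernoff bound and a union bound over $u$ finish the proof.
\end{proof}

\begin{proof}[Proof of the upper bound in Theorem~\ref{thm:matrix}(i)]
We may assume that $n$ is large. With probability $1-O(n^{-9})$, we have
\eqref{eq:ranks}, the conclusion of Lemma~\ref{lem:call}, and the conclusion of
Proposition~\ref{prop:lifetime} for all $n$ roots. The prefix and the initial
$\Residual$ test then cost $O(n^2r^2)$ probes. By memoization, $\Query$ is
evaluated at most once on each vertex of $X\cap R_r$. Every query therefore
costs
\[
  O(n^2r^2)+O(n\log n)\sum_{u\in X\cap R_r}\tau(u)
  =O\Big(n^2r^2+\frac{n\log^5n}r\Big)=O(n^{4/3}\log^5n). \qedhere
\]
\end{proof}

\subsection{Consequence for Maximal Matching}

\begin{proof}[Proof of the upper bound in Theorem~\ref{thm:matrix}(ii)]
Give every \emph{pair} of vertices an independent exponential rank. The greedy
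matching in rank order is the greedy MIS of the line graph, and we use $X$,
$R_r$ and $\tau$ for that graph. Let $r=n^{-1/2}$.

On each query, probe all pairs of rank below $r$ and compute the greedy
matching on the edges found. With probability $1-O(n^{-9})$ this takes
$O(n^{3/2})$ probes. An edge lies in $R_r$ exactly when neither endpoint is
matched so far, so residual tests need no probes, and a query outside $R_r$ is
answered at once.

Otherwise run the memoized recursion on $R_r$. A call at an edge $e$ scans, by
increasing rank, the fewer than $2n$ pairs that meet $e$. It stops by rank
$\tau(e)$. As in \eqref{eq:ranks}, with probability $1-O(n^{-8})$ this costs
$O(n\tau(e))$ probes for every $e\in R_r$. Apply
Proposition~\ref{prop:lifetime} to the line graph, with a union bound over its
at most $n^2$ roots. With probability $1-O(n^{-8})$, every recursion costs
$O(n\log^4n/r)=O(n^{3/2}\log^4n)$ probes.
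\end{proof}

\section{Open questions}

Two questions about the dependence on the degree remain.
\begin{itemize}
\item Is there an LCA for MIS, or at least for Maximal Matching, with
$\tO(\Delta^2)$ adjacency list probes? By Theorem~\ref{thm:degree} it would be
optimal up to logarithmic factors.
\item Our lower bounds concern the most expensive query. Can the
\emph{expected} number of probes be near-linear in $\Delta$ for each fixed
query?
\end{itemize}

\section*{AI Disclosure}
The results, proofs and text of this paper were produced by an AI system. They
have not been checked by a human or by a proof assistant.

\end{document}
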